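\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\tor}{\mathbb T^d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ff}{\mathbf f}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}\ }

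\begin{document}
\begin{center}
{\Large\bf Nonlinear diffusion from a many-body Schr\"odinger equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a quantum anharmonic crystal in which each atom is tied to a long string. Crystal and strings evolve together under a time-independent Hamiltonian. We prove that the diffusively rescaled displacement field solves a nonlinear diffusion equation, with coefficients given by the quantum free energy. This holds in every dimension, at every positive temperature, for every coupling to the strings, and for a bounded anharmonicity of any size, convex or not. No Markov approximation, weak coupling limit or ergodic hypothesis is used. The main step is an ergodic theorem: homogeneous stationary states with finite excess free energy per site are KMS states.
\end{abstract}

\section{Introduction}

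One of the oldest tasks of nonequilibrium statistical mechanics is to obtain a diffusion equation from reversible microscopic motion. For quantum systems the usual road passes through a master equation. A weak coupling or low density limit turns the environment into Markovian noise, and the resulting semigroup is then studied at long times. Clark, De Roeck and Maes \cite{CDM} carry out the latter analysis for a particle on the lattice, with the master equation as their starting point. In the end one would like to start from the Hamiltonian itself, to keep all couplings fixed, and to treat a macroscopic number of interacting degrees of freedom. The present paper does so for an anharmonic crystal.

For a single particle much is known. Diffusion beyond the kinetic time scale was obtained for a weak random potential in \cite{ESY}. Diffusion for all times was obtained for a particle weakly coupled to thermal fields in \cite{DFP,DF,DK}. For many-body Schr\"odinger dynamics, hydrodynamic limits have been proved on the Euler scale for quasi-free systems \cite{MS} and for disordered harmonic chains \cite{Han,HH}. Nachtergaele and Yau \cite{NY} treat interacting fermions, but under the hypothesis, among others, that suitable stationary states are Gibbs states. Such ergodic statements are hard to prove even in the presence of a bath. For one anharmonic oscillator coupled to a Bose field, the return to equilibrium theorems of \cite{Maa,Spo,Kon} require a small anharmonicity.

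Our bath is the string of Lamb \cite{Lamb}, a standard Hamiltonian model of Ohmic friction \cite{CL,FLO}. One string is attached to each atom. At positive temperature the reduced dynamics of the quantum crystal is not Markovian, and we never use it. We prove the ergodic statement for the full system, with no small parameter, and deduce that the macroscopic displacement $w$ obeys
\[
\gamma\,\partial_t w=\operatorname{div}\nabla\sigma(\nabla w).
\]
Here $\gamma$ is the friction and $\sigma$ is the free energy of the tilted quantum crystal. To our knowledge this is the first derivation of a nonlinear diffusion equation from the unitary dynamics of an interacting quantum system with fixed couplings.

The physical picture is simple. A piece of crystal that is out of equilibrium emits radiation that is out of equilibrium. The strings keep a record of that radiation, and each piece of the record carries some free energy. The available free energy per string is bounded, while the record keeps growing. Hence the crystal must be in local equilibrium most of the time.

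Section \ref{mod} contains the model and the results, the main one being Theorem \ref{main}. Section \ref{disc} discusses the limiting equation, the method, examples and the classical counterpart. The proofs are in Section \ref{proofs}.

\section{Model and results}\label{mod}

\subsection{A translation invariant Hamiltonian}

Fix $d\ge1$ and $\beta,\gamma>0$, and put $\hbar=1$. A \emph{column} is an atom of unit mass fastened to one end of a string of length $R$, whose other end is free. Its Hamiltonian is
\[
h=\frac{p^2}2+\int_0^R\Big(\frac{\pi(s)^2}{2\gamma}+\frac\gamma2\,\varphi'(s)^2\Big)ds,\qquad q=\varphi(0).
\]
It is quantized through its normal modes. These are a free centre of mass and a sequence of oscillators with linearly growing frequencies. We also use the pinned Hamiltonians $h_\lambda=h+\lambda q^2/2$, $\lambda\geq 0$, and write $q^\lambda(t)=e^{ith_\lambda}qe^{-ith_\lambda}$. For $\lambda>0$, $h_\lambda$ is a sum of independent oscillators and $Z_R(\lambda)=\Tr e^{-\beta h_\lambda}$ is finite. All Gibbs states below have inverse temperature $\beta$.

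Place a column of length $R=R_N$ at each site of $\Lambda=(\Z/N\Z)^d$. Let $\nabla_i$ be the forward difference in direction $i$, and $\Delta=-\nabla^*\nabla$. The Hamiltonian and the Heisenberg evolution are
\begin{equation}\label{ham}
H=\sum_{x\in\Lambda}h_x+U(q),\qquad U(q)=\sum_{x\in\Lambda}\sum_{i=1}^dV(\nabla_iq_x+u_i),\qquad \tau_t(A)=e^{itH}Ae^{-itH}.
\end{equation}
The \emph{tilt} $u\in\R^d$ is an auxiliary parameter, equal to $0$ in Theorem \ref{main}. We write $\rho(A)=\Tr\rho A$, and $S(\rho|\omega)=\Tr\rho(\log\rho-\log\omega)$ for the relative entropy.

Orthogonal transformations of $\R^\Lambda$ leave $\sum_xh_x$ invariant. Every orthonormal basis of $\R^\Lambda$ therefore factorizes the Hilbert space into columns. The column in direction $v$ has the variables $q_v=\sum_xv_xq_x$, $\varphi_v=\sum_xv_x\varphi_x$, and so on. The column in the constant direction does not appear in $U$ and decouples. Let $\cH^\circ$ be the Hilbert space of the remaining, zero-sum, directions, and let $H^\circ_{N,u}$ be their Hamiltonian. It has a Gibbs state $\omega_{N,u}$, and we define
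\[
\sigma_N(u)=-\frac1{\beta N^d}\log\frac{\Tr e^{-\beta H^\circ_{N,u}}}{\Tr e^{-\beta H^\circ_{N,0}}}.
\]

\subsection{Assumptions}

There is one assumption on the interaction, in force throughout, and one on the initial state.

\begin{assumption}[Interaction]\label{aV}
$V(r)=r^2/2+W(r)$, where $W\in C^3(\R)$ is bounded together with its first three derivatives.
\end{assumption}

No smallness, symmetry or convexity is required. The rescaled displacement is the operator
\[
w^N(y,t)=N^{-1}\tau_{N^2t}(q_{\lfloor Ny\rfloor}),\qquad y\in\tor=\R^d/\Z^d .
\]

\begin{assumption}[Initial state]\label{aI}
The density matrices $\rho_N$ satisfy the following, with $C$ independent of $N$.
\begin{enumerate}
\item The restriction $\rho_N^\circ$ to $\cH^\circ$ obeys $S(\rho_N^\circ|\omega_{N,0})\le CN^d$.
\item For some $w_0\in L^2(\tor)$, $\int\rho_N(|w^N(y,0)-w_0(y)|^2)\,dy\to0$.
\item For $v\in\R^\Lambda$ and $0\le s,t\le R_N$, $\rho_N(|q^0_v(t)-q_v^0(s)|^2)\le C(1+|t-s|)\,|v|^2$.
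\end{enumerate}
\end{assumption}

The first condition says that the excess free energy is at most extensive. The third concerns only the linear motion of uncoupled columns. It excludes macroscopic waves travelling towards the crystal, which would act as an external force. Section \ref{examples} verifies all three conditions for a crystal released from a deformed position.

\subsection{Result}

\begin{theorem}\label{main}
Let $T>0$, $R_N\ge TN^2$ and $u=0$, and take Assumptions \ref{aV} and \ref{aI}. Then
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T}\int_{\tor}\rho_N\big(|w^N(y,t)-w(y,t)|^2\big)\,dy=0,
\]
where $w\in C([0,T];L^2)\cap L^2(0,T;H^1)$ is the unique weak solution of
\begin{equation}\label{pde}
\gamma\,\partial_tw=\operatorname{div}\nabla\sigma(\nabla w),\qquad w(\cdot,0)=w_0,
\end{equation}
and $\sigma=\lim_N\sigma_N$.
\end{theorem}

The next proposition shows that \eqref{pde} is the gradient flow of a convex functional of quadratic growth. Existence and uniqueness of $w$ are then standard \cite{Bre}.

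\begin{proposition}\label{tension}
If $R_N\to\infty$, then $\sigma_N$ converges locally uniformly to a function $\sigma$ that does not depend on the sequence $R_N$. It is of class $C^{1,1}$, with $0\le D^2\sigma\le\sup V''$. Both $\sigma(u)-|u|^2/2$ and $\nabla\sigma(u)-u$ are bounded.
\end{proposition}

Both results rest on an ergodic theorem. Fix a tilt $u$ and any sequence $R_N\to\infty$. Call a sequence of states $\varrho_N$ on $\cH^\circ$ \emph{admissible} if each $\varrho_N$ is translation invariant and
\begin{equation}\label{adm}
S(\varrho_N|\omega_{N,u})\le CN^d,\qquad \lim_{N\to\infty}\|\varrho_N\circ\tau_t-\varrho_N\|=0\quad\text{for every }t.
\end{equation}
Any sequence with this entropy bound becomes admissible after averaging over translations and over a time interval whose length diverges, however slowly. A \emph{limit state} is a limit point of the multi-time correlations of local observables of crystal and strings. The formal definition is \eqref{limit}. A limit state determines a translation invariant law $\Pp$ of the commuting variables $r=\nabla q+u$ on $\Z^d$. Let $M_\ell$ denote averaging over a cube of side $\ell$. The ergodic averages
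\[
\bar r=\lim_{\ell\to\infty}M_\ell r,\qquad J=\lim_{\ell\to\infty}M_\ell V'(r),
\]
with $V'$ applied to each component, are the strain and the stress. They are random vectors in $\R^d$.

\begin{theorem}\label{erg}
For every limit state of an admissible sequence:
\begin{enumerate}
\item The state satisfies the KMS condition at inverse temperature $\beta$.
\item $J=\nabla\sigma(\bar r)$ holds $\Pp$-almost surely.
\end{enumerate}
\end{theorem}

Uniqueness of the KMS state with a given strain is neither assumed nor claimed.

\section{Discussion}\label{disc}

\subsection{Properties of the limiting equation}

For $d=1$ the stretch $r=\partial_yw$ is a conserved density. Equation \eqref{pde} is then Fick's law $\partial_tr=\partial_y(D(r)\partial_yr)$, with the Einstein relation $D=\sigma''/\gamma$.

The remarks in this paragraph are not used in the proofs. By the Feynman--Kac formula, $\sigma_N$ is the free energy of a field of $\beta$-periodic paths. If $V''\ge c>0$, Pr\'ekopa's theorem \cite{BL} gives $D^2\sigma\ge c$, so that \eqref{pde} is uniformly parabolic. For $W(r)=\ep\cos r$, first order perturbation theory gives
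\[
\sigma(u)=\frac{|u|^2}2+\ep e^{-s^2/2}\sum_i(\cos u_i-1)+O(\ep^2),\qquad
s^2=\frac1{d\beta}\sum_{\nu\in\frac{2\pi}\beta\Z}\int\frac{\lambda(\kappa)}{\nu^2+\gamma|\nu|+\lambda(\kappa)}\frac{d\kappa}{(2\pi)^d},
\]
where $\lambda(\kappa)$ is the symbol of $-\Delta$. The Brascamp--Lieb inequality \cite{BL} bounds the remainder uniformly in $N$. Classically only the term $\nu=0$ would be present. Thus the limiting equation is nonlinear, and its coefficients depend on the quantum fluctuations and on the bath.

The result has clear limits. The strings carry away the heat that is produced, so the motion is isothermal, and we say nothing about Fourier's law in an isolated crystal. Displacements are scalar, quartic potentials are not covered, and we obtain no rate of convergence.

\subsection{Idea of proof: the entropy of the radiation}

Relative entropy is conserved by \eqref{ham}, so there is no entropy production in time. We count entropy along the strings instead. Choose many finite families of modes, called windows, far out on the strings. Replacing all of them by fresh thermal modes cannot release more free energy than the system has. Some window must therefore already be nearly thermal, and nearly independent of whatever happened after it was emitted. This yields the KMS condition for outgoing waves, and likewise for incoming ones. The replacement has to cost almost no work, and the windows are built for that purpose as in the proof of the Weyl--von Neumann theorem \cite[X.2]{Kato}. The difference between the incoming and the outgoing wave is proportional to the velocity of the atom. Starting from this, we extend the KMS condition to all observables.

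Next, no work can be extracted from a product of KMS states \cite{PW,Sew}. We apply this to a unitary that permutes three copies of the system inside a thin slab. It follows that the relation between strain and stress is monotone, and this identifies it with $\nabla\sigma$. An energy estimate for monotone equations completes the proof.

\subsection{Examples}\label{examples}

Let $w_0$ be Lipschitz. Hold atom $x$ near $a_x=Nw_0(x/N)$ by a unit spring, and let $\rho_N$ be the Gibbs state of $\sum_x[h_x+(q_x-a_x)^2/2]$. At time zero the Hamiltonian becomes \eqref{ham}. We check Assumption \ref{aI}, using the formulas at the start of Section \ref{proofs}.

The state is a rigid shift of the Gibbs state of pinned columns, so $q_x-a_x$ has bounded variance. This gives condition 2, and also $\rho_N(U)\le CN^d$. With $\lambda$ running over the nonzero eigenvalues of $-\Delta$, \eqref{Z} then gives
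\[
S(\rho_N^\circ|\omega_{N,0})\le CN^d+\sum_\lambda\log\frac{Z_R(\lambda)}{Z_R(1)}\le CN^d+\frac12\sum_\lambda|\log\lambda|\le C'N^d .
\]
The increments $q^0_x(t)-q_x^0(s)$ are unaffected by rigid shifts, so they are centered and independent. Since $q^0(t)=q^1(t)+\int_0^tk_0(t-t')q^1(t')dt'$, each has the form $\Phi(\delta_t-\delta_s+g)$ with $\|g\|_{L^2}^2\le C(1+|t-s|)$. By \eqref{var}, its variance is bounded by the quadratic form of the exponentially decaying kernel $k_e/\beta+\beta k'/12$. This gives condition 3.

Long strings are necessary. For fixed $R$ and $W=0$ the system is a harmonic crystal with undamped sound waves.

\subsection{A classical analogue}

Classical thermal strings produce friction and white noise, so the classical crystal follows a Langevin equation. Its overdamped version is the $\nabla\phi$ interface model. Funaki and Spohn \cite{FS} derived the analogue of \eqref{pde} for that model with strictly convex $V$. Deuschel, Nishikawa and Vignaud \cite{DNV} allow nonconvex $V$, assuming uniqueness of the ergodic Gibbs measure for each tilt and strict convexity of $\sigma$. Uniqueness can fail for potentials of our type \cite{BK}.

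For Markov processes, the Gibbs property of stationary states follows from the decrease of free energy \cite{Hol,GPV}. Our window argument is a Hamiltonian substitute for that method. The use of incoming and outgoing waves for ergodic questions goes back to Lax--Phillips theory, which Jak\v si\'c and Pillet \cite{JP} applied to finite classical systems at arbitrary coupling. Cutting and pasting configurations is the usual way to prove convexity of a classical surface tension \cite{FS,She}, and Lemma \ref{mono} is a unitary version of that idea.

\section{Proofs}\label{proofs}

Constants never depend on $N$ or $R$. Test functions and lattice vectors are fixed before $N\to\infty$, and statements about them are meant for large $N$. Every Hamiltonian that occurs is quadratic up to a bounded term. Identities between unbounded operators are meant on the form domain of $\sum_x(h_x+q_x^2/2)$, which is invariant under the dynamics. Lattice translations are denoted by $\vartheta_x$.

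\paragraph{Linear fields.}
Let $k_\lambda$ be the odd function that solves $k_\lambda''+\gamma k_\lambda'+\lambda k_\lambda=0$ for $t>0$, with $k_\lambda(0)=0$ and $k_\lambda'(0)=1$. Put $k=k_1$ and $k_e(t)=1-\int_0^tk$. An impulse on the atom launches a wave that exerts the force $-\gamma\dot q$ and needs a time $2R$ to come back. Hence
\begin{equation}\label{resp}
i[q^\lambda(t),q]=k_\lambda(t),\qquad |t|<2R .
\end{equation}
For $\lambda>0$, the normal mode expansion of the left side is $\int\nu^{-1}\sin(\nu t)\,\mu_{R,\lambda}(d\nu)$. Here $\mu_{R,\lambda}$ is a probability measure on $(0,\infty)$, and the static response is $\int\nu^{-2}d\mu_{R,\lambda}=1/\lambda$.

Let $\cT$ be the space of compactly supported real finite measures on $\R$, and let $\hat f(\nu)=\int e^{i\nu t}f(dt)$. In the Gibbs state of $h_\lambda$, the variance of $\int q^\lambda(t)f(dt)$ is
\begin{equation}\label{var}
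\int|\hat f|^2\,\frac{\coth(\beta\nu/2)}{2\nu}\,d\mu_{R,\lambda}\le\int|\hat f|^2\Big(\frac1{\beta\nu^2}+\frac\beta{12}\Big)d\mu_{R,\lambda}.
\end{equation}
Taking for $f$ the Dirac mass $\delta$ at $0$, we get
\begin{equation}\label{Z}
0\le-\frac d{d\lambda}\log Z_R(\lambda)\le\frac1{2\lambda}+\frac{\beta^2}{24}.
\end{equation}

We parametrize local linear fields by $\Phi(f)=\int q^1(t)f(dt)$, $f\in\cT$. Then $q=\Phi(\delta)$, and $h_1$ evolves $\Phi(f)$ into $\Phi(f_t)$, where $f_t$ is $f$ shifted by $t$. The generator of the shift is $Df=-f'$. On $|t|<2R$, the cosine transforms of $\mu_{R,1}$ and $\nu^{-2}\mu_{R,1}$ are $k'$ and $k_e$. Both measures therefore converge weakly as $R\to\infty$, and the thermal variance of $\Phi(f)$ tends to
\[
\|f\|^2=\int_0^\infty|\hat f|^2\,d\mathsf m,\qquad
d\mathsf m=\frac\gamma\pi\,\frac{\nu\coth(\beta\nu/2)}{(1-\nu^2)^2+\gamma^2\nu^2}\,d\nu .
\]
The completion $\fk$ of $\cT$ in this norm is the real Sobolev space $H^{-3/2}(\R)$. Through $f\mapsto\hat f$ it is also the complex space $L^2(\mathsf m)$, regarded as a real Hilbert space, with $D=i\nu$. The commutator is the continuous nondegenerate form
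\[
\{f,g\}:=i[\Phi(f),\Phi(g)]=\iint k(t-s)f(dt)g(ds)=2\operatorname{Im}\int\hat f\,\overline{\hat g}\,\tanh(\beta\nu/2)\,d\mathsf m .
\]

D'Alembert's formula and the boundary condition $\gamma\varphi'(0)=\ddot q^1+q^1$ give, as distributions in $s$,
\begin{equation}\label{string}
\varphi(s)=\frac{q^1(s)+q^1(-s)}2+\frac1{2\gamma}\int_{-s}^s(\ddot q^1+q^1)\,dt .
\end{equation}
So smeared string variables are of the form $\Phi(f)$. Put $L_\pm g=g''\mp\gamma g'+g$ and $\check g(t)=g(-t)$. For $g\in C_c^\infty(0,\infty)$, the incoming and outgoing waves are
\begin{equation}\label{inout}
\int g\,(\gamma\varphi'+\pi)\,ds=\Phi(L_+g),\qquad\int g\,(\gamma\varphi'-\pi)\,ds=\Phi(L_-\check g).
\end{equation}
Note that $\|L_\pm g\|\le C\|g\|_{H^1}$. The spaces $\cD_\pm=L_\pm C_c^\infty(\R)$ are dense in the domain of $D$ for the graph norm, since $L_\pm$ maps $H^{3/2}$ isomorphically onto $H^{-1/2}$. The equation for $k$ gives causality: $\{f,g\}=0$ if $f\in\cD_+$ is supported to the right of $g$, or if $f\in\cD_-$ is supported to the left of $g$.

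Let $F_x=q_x-\partial U/\partial q_x$, and write $\Phi_v=\sum v_x\Phi_x$ and $F_v=\sum v_xF_x$. Duhamel's formula reads
\begin{equation}\label{duh}
\tau_t\Phi_v(f)=\Phi_v(f_t)+\int_0^t\{f_{t-s},\delta\}\,\tau_sF_v\,ds .
\end{equation}
In particular, string variables move freely until they reach the atom.

A \emph{field} will mean a finite real linear combination of operators $\tau_t\Phi_v(f)$ and $\int g(t)\tau_tq_v\,dt$. Here $f\in\cT$, $g\in C_c^\infty(\R)$, and $v$ is finitely supported with zero sum. By Duhamel's formula relative to the harmonic crystal, a field is a linear field plus a bounded operator, and so it is self-adjoint. For such operators let $\|[X,Y]\|$ be the least $c$ with $\|[e^{iaX},e^{ibY}]\|\le c|ab|$ for all real $a,b$. Equivalently, it is the least $c$ with $\|e^{ibY}Xe^{-ibY}-X\|\le c|b|$. Reordering the Trotter product gives
\begin{equation}\label{bch}
\|e^{i(X+Y)}-e^{iX}e^{iY}\|\le\tfrac12\|[X,Y]\| .
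\end{equation}
We need a bound of Lieb--Robinson type, cf.\ \cite{NRSS}.

\begin{lemma}\label{LR}
For fields $X,Y$, for $g\in\cT$ and for $|t|\le1$,
\[
\|[X,\Phi_y(g)]\|\le C_X\|g\|e^{-|y|},\quad \|[X,\vartheta_yY]\|\le C_{X,Y}e^{-|y|},\quad\|[\tau_tX-X,Y]\|\le C_{X,Y}|t| .
\]
The first two bounds also hold for $X=\tau_sF_v$, locally uniformly in $s$. Moreover, there is $s_0(X)$ such that $X$ commutes with all string variables smeared with functions in $C_c^\infty(s_0,\infty)$.
\end{lemma}

\begin{proof}
A bounded function with two bounded derivatives is operator Lipschitz \cite{AP}. Thus $\|W'(A)-W'(B)\|\le C\|A-B\|$ for self-adjoint $A,B$ with bounded difference. The numbers $c_x(t)=\|[\tau_tq_x,\Phi_y(g)]\|$ are locally bounded in $t$, and \eqref{duh} gives
\[
c_x(t)\le C\|g\|\delta_{xy}+C\Big|\int_0^t\sum_{|x'-x|\le1}c_{x'}(s)\,ds\Big| .
\]
By Gronwall's inequality, $c_x(t)\le C\|g\|e^{C|t|-|x-y|}$. Insert this in \eqref{duh} for general $f$, and use that $k$ is bounded and Lipschitz. This proves the bounds when $Y$ is a linear field at time zero. Time translation and subadditivity give the general case. For the last claim, a distant string variable evolves freely over a bounded time, and so remains in a region on which $\Phi(f)$ does not depend.
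\end{proof}

\paragraph{Limit states and entropy bounds.}
Fix an admissible sequence and a free ultrafilter on $\mathbb N$. Let $\mathfrak A$ be the $*$-algebra of sequences, indexed by $N$, spanned by products of the operators $e^{iX}$ with $X$ a field. The limit state is
\begin{equation}\label{limit}
\langle A\rangle=\lim_N\varrho_N(A),\qquad A\in\mathfrak A,
\end{equation}
with the limit taken along the ultrafilter. It is invariant under $\tau_t$ and $\vartheta_x$. Let $\Omega$ and $\cM$ be the cyclic vector and the von Neumann algebra of its GNS representation.

We shall use the following entropy balance twice, cf.\ \cite{ELV}. Write $H^\circ=H^\circ_{N,u}$. Let $K$ be a Hamiltonian on a tensor factor of $\cH^\circ$. Let $\varrho'$ arise from $\varrho$ by tracing out that factor and inserting the Gibbs state of $K$. Writing out the entropies gives
\begin{equation}\label{bal}
\begin{split}
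S(\varrho|\varrho')&=S(\varrho|\omega_{N,u})-S(\varrho'|\omega_{N,u})+\beta(\varrho'-\varrho)(H^\circ-K)\\
&\le S(\varrho|\omega_{N,u})+\beta(\varrho'-\varrho)(H^\circ-K).
\end{split}
\end{equation}
All terms are finite in our applications. Indeed, finite relative entropy implies finite energy and entropy, because $e^{-\beta H^\circ/2}$ is trace class.

Let $E$ be the space of zero-sum vectors supported in a fixed cube, and extend $\Phi$ linearly to $E\otimes\cT$. Consider $Q=\sum Q_{ij}\Phi(\ff_i)\Phi(\ff_j)$ with a real symmetric matrix $Q_{ij}$. We write $\tr Q=\sum Q_{ij}(\ff_i,\ff_j)$, and $\|Q\|_2$ for the Hilbert norm of the tensor $\sum Q_{ij}\ff_i\otimes\ff_j$.

\begin{lemma}\label{HS}
A state with $S(\varrho|\omega_{N,u})\le CN^d$ satisfies $\varrho(\sum_x|\nabla q_x|^2)\le C'N^d$. Uniformly over translation invariant states with this entropy bound,
\begin{equation}\label{hs}
\limsup_N|\varrho_N(Q)|\le C_E\big(|\tr Q|+\|Q\|_2\big).
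\end{equation}
The same bound, with another constant, holds in a limit state, in a product of three limit states, and in any state dominated by a multiple of such a product.
\end{lemma}

\begin{proof}
The entropy inequality gives
\[
\tfrac\beta4\varrho\Big(\sum|\nabla q|^2\Big)\le S(\varrho|\omega_{N,u})+\log\Tr e^{-\beta(H^\circ-\sum|\nabla q|^2/4)}-\log\Tr e^{-\beta H^\circ}.
\]
Since $W$ is bounded, the difference of logarithms is at most $CN^d+\sum_\lambda\log(Z_R(\lambda/2)/Z_R(\lambda))$, with the sum over the nonzero eigenvalues of $-\Delta$. This is $O(N^d)$ by \eqref{Z}.

Take $cN^d$ disjoint translates of the cube, and let $q_*$ be the projection of $q$ on the sum of the corresponding translates of $E$. Apply \eqref{bal} with $K$ the sum of the Hamiltonians $h_1$ of the columns in those directions. Only $U-|q_*|^2/2$ contributes to $(\varrho'-\varrho)(H^\circ-K)$. The Poincar\'e inequality in each cube gives $|q_*|^2+|\nabla(q-q_*)|^2\le C|\nabla q|^2$, and \eqref{var} gives $\varrho'(|q_*|^2)\le CN^d$. Hence $S(\varrho|\varrho')\le CN^d$. Relative entropy is monotone, and it is superadditive relative to a product state. So, by translation invariance, the restriction of $\varrho$ to the columns of $E$ has relative entropy at most $C_E$ with respect to the pinned Gibbs state.

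Add an independent copy of these columns in the pinned Gibbs state, with commutation relations of the opposite sign. The operators $\Xi_i=\Phi(\ff_i)+\Phi^{\rm aux}(\ff_i)$ commute. By monotonicity, their joint law has relative entropy at most $C_E$ with respect to the centered Gaussian law with twice the thermal covariance. For the moment, compute $\tr Q$ and $\|Q\|_2$ with the thermal covariance at finite $R$. Under the Gaussian law, $|Q(\Xi)-2\tr Q|/\|Q\|_2$ has an exponential moment with universal constants, as one sees by diagonalizing $Q$. The entropy inequality therefore gives $\E|Q(\Xi)-2\tr Q|\le C_E\|Q\|_2$. Since $\E Q(\Xi)=\varrho(Q)+\tr Q$, we obtain \eqref{hs} as $R\to\infty$.

The bound on the relative entropy of the law of $\Xi$ passes to weak limits by lower semicontinuity, and to products by additivity. It passes to dominated states, because $\mathsf p'\le c\,\mathsf p$ implies $S(\mathsf p'|\mathsf g)\le c(S(\mathsf p|\mathsf g)+1)+\log c$. This proves the last statement.
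\end{proof}

In particular, the second moment of $\Phi(\ff)$ is at most $C_E\|\ff\|^2$ in all these states. The laws of $r=\nabla q+u$ are therefore tight, and their limit $\Pp$ has finite second moments.

Call a sequence of fields $X_n$ \emph{null} if $\limsup_N\varrho_N(X_n^2)\to0$ and $\limsup_N\|[X_n,Y]\|\to0$ for every field $Y$. In that case $e^{iX_n}\to1$ on $\mathfrak A\Omega$, and by \eqref{bch}
\begin{equation}\label{null}
e^{i(X+X_n)}\to e^{iX}\quad\text{strongly, for every field }X .
\end{equation}
By \eqref{duh} and the two lemmas, $\Phi_v(f_n)$ is null if $\|f_n\|\to0$, and $\tau_tX-X$ is null as $t\to0$. Hence $\tau_t$ is implemented by a strongly continuous group $e^{itL}$ with $L\Omega=0$. The continuity in $t$ is uniform in $N$, so the limit \eqref{limit} commutes with time integrals.

\paragraph{Almost invariant modes.}
Let $P$ be a finite dimensional subspace of $\cT^1=\{f\in\cT:f'\in\cT\}$ with a symplectic basis $e_j,e_j'$, normalized by $\{e_j',e_j\}=1$. Let $\Pi$ be the symplectic projection onto $P$, and $\Pi^\perp=1-\Pi$. Let $h_P$ be the quadratic Hamiltonian in the fields $\Phi(P)$ that generates $e^{t\Pi D}$ on $P$. Put
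\[
Q_P=\sum_j\big[\Phi(e_j')\Phi(\Pi^\perp De_j)-\Phi(e_j)\Phi(\Pi^\perp De_j')\big].
\]
The two factors in each product commute. For $e\in P$ one has $i[h_P+Q_P,\Phi(e)]=\Phi(De)$. Therefore
\begin{equation}\label{split}
h_1-h_P-Q_P\quad\text{commutes with }\Phi(P).
\end{equation}
Thus $Q_P$ is the coupling between the modes in $P$ and the rest of the column.

\begin{lemma}\label{WvN}
Let $f\in\cT$, let $t_0,\ep>0$, and let $\cD$ be $\cD_+$ or $\cD_-$. One can choose $P\subset\cD$ so that $h_P$ is positive definite, $\|f_t-e^{t\Pi D}\Pi f\|<\ep$ for $|t|\le t_0$, and the tensor
\[
\sum_j\big(e_j'\otimes\Pi^\perp De_j-e_j\otimes\Pi^\perp De_j'\big)
\]
has norm and absolute trace less than $\ep$.
\end{lemma}

\begin{proof}
We first work in $L^2(\mathsf m)$. Choose $a>0$ so that the part of $\hat f$ outside $[a,1/a]$ has norm less than $\ep/2$. Divide $[a,1/a]$ into intervals $I_j$ of length $\kappa$. Let $\hat e_j$ be a positive multiple of the indicator of $I_j$ and $\hat e_j'=i\hat e_j$, normalized as above. Then $\|e_j\|\le C_a$. The projection $\Pi$ takes the mean over each $I_j$ with respect to $\tanh(\beta\nu/2)d\mathsf m$, and vanishes outside $[a,1/a]$. Let $\nu_j\in I_j$ be the mean of $\nu$. Then $h_P$ is a sum of oscillators with frequencies $\nu_j$. Since $\hat f$ is continuous, the approximation of $f_t$ holds for small $\kappa$.

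The transform of $\Pi^\perp De_j$ is $i(\nu-\nu_j)\hat e_j$. The tensor thus has $O(1/\kappa)$ mutually orthogonal terms of norm $O(\kappa)$, so its norm is $O(\kappa^{1/2})$. Its trace is $2\sum_j\int(\nu-\nu_j)\hat e_j^2\,d\mathsf m$. Each integral is $O(\kappa^2)$, because it vanishes when the smooth weight $\tanh(\beta\nu/2)$ is inserted. So the trace is $O(\kappa)$.

Fix $\kappa$ small. Approximate the finitely many $e_j,e_j'$ by elements of $\cD$ in the graph norm of $D$, and apply the symplectic Gram--Schmidt procedure. All the required properties are stable under this perturbation.
\end{proof}

\paragraph{The KMS condition.}
For $A,B\in\cM$ and $\hat\psi\in C_c^\infty(\R)$, define
\[
\mathcal K_\psi(A,B)=\int\big[\psi(t)\langle A\,\tau_tB\rangle-\psi(t+i\beta)\langle(\tau_tB)A\rangle\big]dt .
\]
The KMS condition says that all these numbers vanish \cite[Prop.~5.3.12]{BR}. Let $\cG$ be the set of $B\in\cM$ such that $\mathcal K_\psi(A,B)=0$ for all $\psi$ and all $A\in\cM$. It suffices to test $A\in\mathfrak A$.

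The set $\cG$ is a weakly closed $\tau$-invariant subspace. It is also an algebra. Indeed, an entire analytic element $B$ lies in $\cG$ exactly when $\langle A\tau_{i\beta}B\rangle=\langle BA\rangle$ for all $A$, and this property is stable under products. Gaussian time averages show that such elements are dense in $\cG$.

\begin{lemma}\label{waves}
Let $f\in\cD_-$ be supported in $(-\infty,0)$, or let $f\in\cD_+$ be supported in $(0,\infty)$. Then $B=e^{i\Phi_v(f)}$ belongs to $\cG$ for every finitely supported zero-sum $v$.
\end{lemma}

\begin{proof}
We treat $\cD_-$. For $\cD_+$, reverse the shifts by $s$ and $b$ below. We may assume $|v|=1$. Fix $A\in\mathfrak A$, $\psi$ and $\ep>0$.

\step{Step 1: a test observable.}
Choose $t_0$ so that $|\psi(t)|+|\psi(t+i\beta)|$ has integral less than $\ep$ over $|t|>t_0$. Take $P\subset\cD_-$ from Lemma \ref{WvN}. Take $s\ge t_0$ so large that $e_{-s}$ is supported in $(-\infty,0)$ for all $e\in P$. Put
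\[
B_t=\exp i\Phi_v\big((e^{t\Pi D}\Pi f)_{-s}\big),\qquad
G=\int\big[\psi(t)\,(\tau_{-s}A)B_t-\psi(t+i\beta)\,B_t\,\tau_{-s}A\big]dt .
\]
By causality and \eqref{duh}, $\tau_{t-s}B=\exp i\Phi_v(f_{t-s})$ for $|t|\le t_0$. The Weyl relations, Lemma \ref{HS} and stationarity give
\begin{equation}\label{G}
\big|\lim_N\varrho_N(G)-\mathcal K_\psi(A,B)\big|\le C\ep .
\end{equation}
Here and below, $C$ does not depend on $\ep$, $P$ or $s$.

\step{Step 2: the entropy of the windows.}
The \emph{window} $(x,m)$ consists of the fields $\Phi_{\vartheta_xv}(e_{-s-mb})$, $e\in P$. It is the image of the window $(0,0)$ under $\vartheta_x\tau_{-mb}$. Put $G_{x,m}=\vartheta_x\tau_{-mb}G$. Choose $b$ so large that windows with different $m$ are supported in disjoint intervals, and that $G$ commutes with all windows having $m\ge1$. This is possible by Lemma \ref{LR}. Then $G_{x,m}$ commutes with all windows $(y,m')$ with $m'>m$.

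Fix large integers $\ell$ and $n$. Let $\Gamma\subset\Lambda$ consist of at least $(N/2\ell)^d$ points with mutual distances at least $\ell$. The windows with $x\in\Gamma$ and $1\le m\le n$ commute with each other and with all $q_y$. By the Stone--von Neumann theorem they define independent tensor factors of $\cH^\circ$.

Let $K$ be the sum of their Hamiltonians $h_P$, and let $Q_{x,m}$ be the corresponding copies of $Q_P$. By \eqref{split} and causality, $H^\circ-K-\sum Q_{x,m}$ commutes with every window. Its expectation is therefore the same in the two states $\varrho_N$ and $\varrho_N'$ of \eqref{bal}. Also $\varrho_N'(Q_{x,m})=0$, because the Gibbs state of $h_P$ is centered. Shifts are isometries of $\fk$, so translation invariance and Lemmas \ref{HS} and \ref{WvN} give $|\varrho_N(Q_{x,m})|\le C\ep$ for large $N$. Thus
\[
S(\varrho_N|\varrho_N')\le CN^d+C\ep\,n|\Gamma| .
\]

\step{Step 3: one window is nearly fresh.}
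Replace the windows by their Gibbs states one at a time, in order of decreasing $m$. Let $\varrho^{(j)}$ be the state after $j$ replacements. The entropies telescope, so $S(\varrho_N|\varrho_N')=\sum_jS(\varrho^{(j-1)}|\varrho^{(j)})$. By Pinsker's inequality there is a $j$ with
\[
\|\varrho^{(j-1)}-\varrho^{(j)}\|\le C(\ell^d/n+\ep)^{1/2}.
\]
Let $(x,m)$ be the window replaced at that step. The state $\varrho^{(j)}$ is the product of the Gibbs state of $h_P$ on this window with a state of the rest. The operators $\vartheta_x\tau_{-mb}B_t$ act on the window and evolve under $h_P$. The KMS property of that Gibbs state gives $\varrho^{(j)}(G_{x,m})=0$. Hence $|\varrho^{(j-1)}(G_{x,m})|\le C(\ell^d/n+\ep)^{1/2}$.

\step{Step 4: undoing the earlier replacements.}
The replacements commute with each other, and those with $m'>m$ do not affect $G_{x,m}$. The remaining ones concern windows $(y,m)$ with $y\ne x$. Let $X_\alpha,Y_\alpha$ be the canonical pairs of these windows. Adjoin copies $X_\alpha',Y_\alpha'$ in the Gibbs state. The replacement is then effected by the rotation through the angle $\pi/2$ generated by $\sum_\alpha(X_\alpha Y_\alpha'-Y_\alpha X_\alpha')$. The commutator of this generator with $G_{x,m}$ is
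\[
\sum_\alpha\big([X_\alpha,G_{x,m}]\,Y_\alpha'-[Y_\alpha,G_{x,m}]\,X_\alpha'\big).
\]
During the rotation, the second moments of $X'_\alpha$ and $Y'_\alpha$ stay below a constant $C_P$, by Lemma \ref{HS}. The commutators coming from $(y,m)$ have norm at most $C_{P,s}e^{-|x-y|}$, by Lemma \ref{LR}. Neither constant depends on $m$, since $\tau_{-mb}$ preserves norms and entropy bounds. Therefore
\[
|\varrho^{(j-1)}(G_{x,m})-\varrho_N(G_{x,m})|\le C_{P,s}\,e^{-\ell/2}.
\]
By \eqref{adm}, $\varrho_N(G_{x,m})-\varrho_N(G)\to0$ uniformly in $x$ and $m\le n$. With \eqref{G} we obtain
\[
|\mathcal K_\psi(A,B)|\le C\ep+C(\ell^d/n+\ep)^{1/2}+C_{P,s}\,e^{-\ell/2}.
\]
Let $n\to\infty$, then $\ell\to\infty$, and then $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erg}, Statement 1]
Call a field $X$ \emph{thermal} if $e^{iaX}\in\cG$ for all real $a$. Thermal fields form a $\tau$-invariant linear space, since by \eqref{bch} the Trotter product converges in norm, uniformly in $N$. By \eqref{null}, if $X+X_n$ is thermal for all $n$ and $X_n$ is null, then $X$ is thermal. We show that all fields are thermal, which gives $\cG=\cM$.

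\step{Step 1: waves.}
Let $\fk_0$ be the closure in $\fk$ of $L_+C_c^\infty(0,\infty)+L_-C_c^\infty(-\infty,0)$. By Lemma \ref{waves}, $\Phi_v(f)$ is thermal for $f\in\fk_0\cap\cT$. A function $y\in H^{3/2}(\R)$ that annihilates $\fk_0$ solves $y''\pm\gamma y'+y=0$ for $\pm t>0$. Neither $y$ nor $y'$ can jump at $0$, since $y'\in H^{1/2}$. So $y$ is a combination of $k$ and $k_e$. We conclude that
\begin{equation}\label{crit}
\Phi_v(f)\ \text{is thermal whenever}\ \int k\,df=\int k_e\,df=0 .
\end{equation}

\step{Step 2: positions.}
Let $g\in C_c^\infty(1,2)$ have integral one, and put $g_n(s)=n^{-1}g(s/n)$. Substituting $k$ for $q^1$ in \eqref{string} gives $0=k(0)$, and substituting $k_e$ gives $1=k_e(0)$. By \eqref{crit}, $q_v-\varphi_v(g_n)$ is thermal. So with $B=e^{iq_v}$ and $Z_n=e^{i\varphi_v(g_n)}$ we have $BZ_n^*\in\cG$, and in particular
\[
\mathcal K_\psi(AZ_n,BZ_n^*)=0\qquad\text{for all }A\in\mathfrak A.
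\]
Fix $t$. For large $n$, both $Z_n$ and $\tau_tZ_n$ commute with $A$ and with $\tau_tB$. Hence
\[
\langle AZ_n\,\tau_t(BZ_n^*)\rangle=\langle A(\tau_tB)\,Z_n\tau_tZ_n^*\rangle,\qquad
\langle\tau_t(BZ_n^*)\,AZ_n\rangle=\langle(\tau_tZ_n^*)Z_n\,(\tau_tB)A\rangle .
\]
The difference $\tau_t\varphi_v(g_n)-\varphi_v(g_n)$ is the time integral of the freely evolved $\pi_v(g_n)/\gamma$. By \eqref{inout}, its test function has norm at most $C|t|\,\|g_n\|_{H^1}\to0$. So $Z_n\tau_tZ_n^*$ and $(\tau_tZ_n^*)Z_n$ tend strongly to $1$. Dominated convergence gives $\mathcal K_\psi(A,B)=0$. Since $v$ is arbitrary, $q_v$ is thermal. Approximation by Riemann sums shows that all the fields $\int g(t)\tau_tq_v\,dt$, $g\in C_c^\infty(\R)$, are thermal too.

\step{Step 3: the remaining direction.}
Let $f\in\cT$, and let $j_\ep$ be an even smooth approximate identity of width $\ep$. Then $\int k_ej_\ep'=0$ and $\int kj_\ep'\to-1$. Thus $f=f^\ep+a\delta+b_\ep j_\ep'$, where $f^\ep$ satisfies \eqref{crit} and $b_\ep$ stays bounded. The field
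\[
\Phi_v(f^\ep)+aq_v+b_\ep\int j_\ep'(t)\,\tau_tq_v\,dt
\]
is thermal. By \eqref{duh}, it differs from $\Phi_v(f)$ by $b_\ep\int j_\ep'(t)\int_0^tk(t-s)\,\tau_sF_v\,ds\,dt$. The kernel in this double integral has $L^1$ norm $O(\ep)$, so the difference is null by Lemmas \ref{LR} and \ref{HS}. Hence $\Phi_v(f)$ is thermal, and so is every field.
\end{proof}

\paragraph{Strain and stress.}
Take three limit states, possibly with different tilts and different sequences $R_N$, and let $\Pp^0,\Pp^1,\Pp^2$ be their laws. Write $r^j=\nabla\eta^j$, where the height $\eta^j$ is defined up to a constant, and put $\eta=(\eta^0,\eta^1,\eta^2)$. An orthogonal map $O$ of $E^3=E\oplus E\oplus E$ acts on $\eta$ by $O\eta=\eta+(O-1)\eta_E$, where $\eta_E$ is the projection on $E^3$. The gradient of $O\eta$ does not depend on the constants.

\begin{lemma}\label{passive}
For almost every triple of ergodic components of $\Pp^0,\Pp^1,\Pp^2$, the product law satisfies
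\begin{equation}\label{pass}
\E\sum_{j,x,i}\big[V(\nabla_i(O\eta+a)^j_x)-V(\nabla_i\eta^j_x)\big]\ge0
\end{equation}
for every cube, every orthogonal map $O$ of $E^3$ and every $a\in E^3$.
\end{lemma}

\begin{proof}
\step{Step 1: conditioning.}
A KMS vector is separating for $\cM$, so $L^\infty(\Pp)$ embeds in $\cM$. Spatial averages of a trigonometric polynomial in $r$ converge strongly to its conditional expectation on the invariant $\sigma$-field. By Lemma \ref{LR} the limit is central. Hence every bounded shift invariant function of $r$ is central. A KMS state weighted by a positive central element is again KMS, and so is a product of KMS states \cite[Sec.~5.3]{BR}.

Let $\langle\cdot\rangle$ now denote the product of the three states, each weighted by a bounded invariant probability density. Let $\Omega$, $L$ and $H$ refer to this triple system. It is enough to prove \eqref{pass} in every such state. The almost sure statement then follows for countably many $(O,a)$, and for all of them by continuity. Since $\eta^j=q^j+u^j\cdot x$, we may replace $\eta$ by $q$ after changing $a$. So we must show
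\begin{equation}\label{goal}
\langle U(Oq+a)-U(q)\rangle\ge0,
\end{equation}
where $U$ is the sum of the three potentials.

\step{Step 2: passivity for Gaussian unitaries.}
The KMS condition gives $\|e^{-\beta L/2}A\Omega\|=\|A^*\Omega\|$. Together with $\beta L\ge1-e^{-\beta L}$, it yields
\begin{equation}\label{eeb}
\beta(A\Omega,LA\Omega)\ge\langle A^*A\rangle-\langle AA^*\rangle
\end{equation}
whenever $A\Omega$ is in the domain of $L$.

Let $P_1\subset\cT^1$ be a finite dimensional symplectic subspace. By \eqref{split} there is an operator $H_{\rm loc}$, independent of $N$, that has the same commutators as $H$ with all $B=e^{i\Phi(\ff)}$, $\ff\in E^3\otimes P_1$. It is a quadratic polynomial in finitely many linear fields, plus finitely many terms $W(r)$. At finite $N$,
\[
\tau_tB-B=i\int_0^t\tau_s(B\mathcal E)\,ds,\qquad\mathcal E=B^*H_{\rm loc}B-H_{\rm loc}.
\]
Here $\mathcal E$ is a linear field plus a bounded continuous function of finitely many $r$'s. The identity passes to the limit when tested against $\mathfrak A$. Indeed, by Lemmas \ref{LR} and \ref{HS}, replacing a linear field $X$ by $(e^{i\ep X}-1)/i\ep$ makes an error $O(\ep)$ uniformly in $N$, and tightness takes care of the bounded function. Hence $LB\Omega=[H_{\rm loc},B]\Omega$. Since $L$ is closed, the same holds for integrals of Weyl operators against Schwartz functions. These are the operators on the modes $E^3\otimes P_1$ that have a Schwartz kernel.

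Let $\cU$ be a unitary that implements an affine symplectic map of these modes, and let $\mathcal N$ be a number operator for them. Apply \eqref{eeb} to $A=\cU e^{-\ep\mathcal N}$. Add finitely many commuting modes so as to include all variables of $H_{\rm loc}$, and let $\mathcal N'$ be the total number operator. By Lemma \ref{HS}, $\Omega$ lies in the form domain of $\mathcal N'$. On that domain $H_{\rm loc}$ is a bounded form, $\cU$ is bounded, and $e^{-\ep\mathcal N}\to1$ strongly. Letting $\ep\to0$, we get
\begin{equation}\label{work}
\langle\cU^*H\cU-H\rangle=\langle\cU^*H_{\rm loc}\cU-H_{\rm loc}\rangle\ge0 .
\end{equation}

\step{Step 3: choice of the unitary.}
Take $P$ from Lemma \ref{WvN} with $f=\delta$ and accuracy $\ep$. Let $\cU_2$ rotate the modes $E^3\otimes P$ by $O$. Then
\begin{equation}\label{rot}
\cU_2^*\,q\,\cU_2=Oq-(O-1)\Phi(\Pi^\perp\delta),\qquad\|\Pi^\perp\delta\|<\ep .
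\end{equation}
Decompose each column in an orthonormal basis of $E^3$ as in \eqref{split}. The sum of the terms $h_P$ is invariant under $\cU_2$. The sum of the terms $Q_P$ changes by a bounded combination of operators of the same form, with the two factors taken from possibly different columns. By Lemmas \ref{HS} and \ref{WvN}, the expectation of this change is $O(\ep)$. Since $h=h_1-q^2/2$ and $O$ is orthogonal, \eqref{rot} shows that $\cU_2$ changes the expectation of $\sum h$ by $O(\ep)$.

Next let $g\in C_c^\infty[0,\infty)$ equal $1$ near $0$. The shift $\varphi\mapsto\varphi+g$ is generated by $\Phi(f)$ with $f(t)=\frac12\operatorname{sgn}(t)(L_+g)(|t|)$, which lies in $\cT^1$. This is the field $p+\int g\pi$, as one finds from \eqref{string} by integration by parts. Let $\cU_1$ shift $\varphi^j_x(s)$ by $a^j_x\,g(s/n)$. It sends $q$ to $q+a$. It changes $\sum h$ by a constant $O(1/n)$ plus a linear field whose test function has norm $O(n^{-1/2})$, by \eqref{inout}.

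Choose $P_1$ to contain $P$ and the generator of this shift, and apply \eqref{work} to $\cU=\cU_1\cU_2$. Let $n\to\infty$ and then $\ep\to0$. The contribution of $\sum h$ vanishes. By \eqref{rot}, the contribution of $U$ tends to the left side of \eqref{goal}. Here we use Lemma \ref{HS} for the quadratic part of $V$, and \eqref{null} for the bounded part.
\end{proof}

Let $\cS\subset\R^d\times\R^d$ be the union, over all limit states, of the supports of the law of $(\bar r,J)$.

\begin{lemma}\label{mono}
The set $\cS$ is monotone: $(\bar r^1-\bar r^0)\cdot(J^1-J^0)\ge0$ for any two of its points.
\end{lemma}

\begin{proof}
Take an ergodic triple with finite second moments for which \eqref{pass} holds. Its strains $\bar r^j$ and stresses $J^j$ are deterministic. Indices $j$ are taken modulo $3$. Put $\chi^j_x=\eta_x^j-\bar r^j\cdot x$. On a cube of side $O(\ell)$,
\begin{equation}\label{sub}
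\E\sum_x|\chi_x^j-\operatorname{mean}\chi^j|^2=o(\ell^{d+2}).
\end{equation}
To see this, write $\chi=M_n\chi+(\chi-M_n\chi)$. The second term has a bounded second moment for fixed $n$. For the first, use the Poincar\'e inequality and the fact that $\E|M_n\nabla\chi|^2\to0$ as $n\to\infty$.

\step{Step 1: a local permutation of the copies.}
With $\zeta=e^{2\pi i/3}$, set $\Psi=\chi^0+\zeta\chi^1+\zeta^2\chi^2$. Up to normalization, $\sum_j\chi^j$ and $\Psi$ are orthogonal coordinates. Keeping the first fixed and multiplying $\Psi$ by $\zeta^{-1}$ replaces $\chi^j$ by $\chi^{j+1}$.

Let $\cR\subset\R^d$ be a rectangular block of any orientation. Let $\theta$ be a smooth real function, equal to $-2\pi/3$ on $\cR$ and supported in a slightly larger block $\cR'$. With $\theta_x=\theta(x/\ell)$, define
\[
m=\frac{\sum_x(e^{i\theta_x}-1)\Psi_x}{\sum_x(e^{i\theta_x}-1)},\qquad (O\Psi)_x=m+e^{i\theta_x}(\Psi_x-m),
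\]
and let $O$ fix $\sum_j\chi^j$. The real part of the denominator is at most $-c\ell^d$. The map $O$ is linear and fixes constants. By the choice of $m$, the function $O\Psi-\Psi=(e^{i\theta}-1)(\Psi-m)$ has zero sum. Since $|O\Psi|^2-|\Psi|^2=2\operatorname{Re}\,\bar m\,(O\Psi-\Psi)$ pointwise, $O$ preserves the norm. So $O$ is an orthogonal map of $E^3$ for a large enough cube.

The weights in $m$ are $O(\ell^{-d})$, so \eqref{sub} also holds for $\Psi-m$. Since $\nabla\theta_x=O(1/\ell)$, we get $\nabla(O\Psi)=e^{i\theta}\nabla\Psi$, up to an error whose expected square sum is $o(\ell^d)$.

\step{Step 2: the energy.}
Let $a^j\in C_c^\infty(\R^d)$ be odd functions. The heights
\[
\tilde\eta^j_x=\bar r^j\cdot x+(O\chi)_x^j+\ell\,a^j(x/\ell)
\]
have the form $O\eta+a$ with $a\in E^3$. Put $\xi^j=\bar r^j-\bar r^{j+1}+\nabla a^j$. Up to a negligible error, $\nabla\tilde\eta^j$ equals $r^{j+1}+\xi^j$ in $\ell\cR$, and $r^j+\nabla a^j$ outside $\ell\cR'$. The layer in between contributes at most $C\ell^d|\cR'\setminus\cR|+o(\ell^d)$ to \eqref{pass}, with $C$ independent of $\theta$.

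Now use $V(r+z)\le V(r)+V'(r)z+c_Vz^2/2$, where $c_V=\sup V''$. The terms $\E V(r^{j+1})-\E V(r^j)$ cancel in the sum over $j$. Divide \eqref{pass} by $\ell^d$, let $\ell\to\infty$, and shrink $\cR'$ to $\cR$. This gives
\begin{equation}\label{star}
\sum_j\int_\cR\Big(J^{j+1}\cdot\xi^j+\frac{c_V}2|\xi^j|^2\Big)+\sum_j\int_{\cR^c}\Big(J^j\cdot\nabla a^j+\frac{c_V}2|\nabla a^j|^2\Big)\ge0 .
\end{equation}
By continuity, \eqref{star} holds for any three points $(\bar r^j,J^j)$ of $\cS$.

\step{Step 3: a thin slab.}
Take $(\bar r^2,J^2)=(\bar r^1,J^1)$ and $(a^0,a^1,a^2)=(a,0,-a)$, where $\nabla a=\bar r^1-\bar r^0$ on $\cR$. Then all $\xi^j$ vanish on $\cR$. Since $\int\nabla a=0$, \eqref{star} becomes
\[
(J^1-J^0)\cdot(\bar r^1-\bar r^0)\ge-\frac{c_V}{|\cR|}\int_{\cR^c}|\nabla a|^2 .
\]
Choose orthonormal coordinates $(y_1,y')$ with the first axis along $\bar r^1-\bar r^0$. Take
\[
\cR=[-1,1]\times[-n,n]^{d-1},\qquad a(y)=|\bar r^1-\bar r^0|\,b(y_1)\,b_\perp(y'/n).
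\]
Here $b$ is odd with $b(y_1)=y_1$ on $[-1,1]$, and $b_\perp$ is an even cutoff equal to $1$ on $[-1,1]^{d-1}$. As $n\to\infty$, the derivatives in $y'$ do not contribute to the right side. What remains is arbitrarily small if $b$ returns to zero slowly and the support of $b_\perp$ is close to $[-1,1]^{d-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tension} and of Theorem \ref{erg}, Statement 2]
On the torus $\sum_x\nabla q_x=0$. Hence $\sigma_N(u)-|u|^2/2$ and $\nabla\sigma_N(u)-u$ are uniformly bounded, and $\nabla\sigma_N(u)=\omega_{N,u}(V'(r))$. By the Gibbs variational principle, $\sigma_N(u)-c_V|u|^2/2$ is an infimum of concave functions, and so it is concave.

\step{Step 1: a virial inequality.}
The Gibbs states $\omega=\omega_{N,u}$ form an admissible sequence. We claim that each of its limit states satisfies
\begin{equation}\label{vir}
\E[(\bar r-u)\cdot J]\le0 .
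\end{equation}
Let $(X,Y)_\omega=\int_0^1\Tr(\omega^sX\omega^{1-s}Y)\,ds$ be the Duhamel product. Rigid shifts of the columns preserve $\sum h_x$. Differentiating with respect to such a shift gives $\beta(q_v,\partial_{v'}U)_\omega=v\cdot v'$ for zero-sum $v,v'$. Let $X_i=M_\ell\nabla_iq$ and $Y_i=M_\ell V'(r_i)$, both evaluated at the origin. Summation by parts and translation invariance give
\[
\beta\sum_i(X_i,Y_i)_\omega=N^{-d}(\tr M_\ell^*M_\ell-1)\le\ell^{-d}.
\]
We use the inequality \cite{DLS}
\[
0\le\omega(X^2)-(X,X)_\omega\le\tfrac\beta{12}\,\omega([X,[H,X]]).
\]
For $X=q_v$ the double commutator equals $|v|^2$, which is $O(\ell^{-d})$ for $X_i$. For $Y_i$ the middle expression is at most $\omega(Y_i^2)\le C$. The Cauchy--Schwarz inequality for this nonnegative form gives $\sum_i\omega(X_iY_i)\le C\ell^{-d/2}$. The product $X_iY_i$ is a continuous function of $r$ that is bounded below. So Fatou's lemma, followed by $\ell\to\infty$, proves \eqref{vir}.

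\step{Step 2: identification of $\cS$.}
Let $\cS'$ be the set of pairs $(u,j)$ where $j$ is a limit point of $\nabla\sigma_N(u)$, for some sequence $R_N\to\infty$. For such a pair there is a limit state with $\E\bar r=u$, $\E J=j$ and \eqref{vir}. If $(z,J')\in\cS$, Lemma \ref{mono} gives
\[
0\le\E[(\bar r-z)\cdot(J-J')]=(u-z)\cdot(j-J')+\E[(\bar r-u)\cdot J]\le(u-z)\cdot(j-J').
\]
So every point of $\cS'$ is monotonically related to all of $\cS$. The same computation therefore applies with $(z,J')\in\cS'$, and $\cS\cup\cS'$ is monotone.

Let $\sigma$ be a locally uniform limit of a subsequence of $\sigma_N$. It is semiconcave. Along the subsequence, $\nabla\sigma_N\to\nabla\sigma$ wherever $\sigma$ is differentiable. Hence $\nabla\sigma$ is monotone almost everywhere, and $\sigma$ is convex. Thus $0\le D^2\sigma\le c_V$ and $\sigma\in C^{1,1}$. The graph of a continuous monotone map on $\R^d$ is maximal monotone. The graph of $\nabla\sigma$ is contained in $\cS\cup\cS'$, so it equals that set. This proves Statement 2. Together with $\sigma(0)=0$, it also shows that $\sigma$ depends neither on the subsequence nor on $R_N$.
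\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $q(t)=\tau_tq$ for $0\le t\le TN^2$. For families of operators indexed by $\Lambda$ we use the real scalar product $(X,Y)_N=N^{-d}\sum_x\operatorname{Re}\rho_N(X_x^*Y_x)$ and its seminorm $\|\cdot\|_N$. Relative entropy is conserved, so Lemma \ref{HS} gives $\|\nabla q(t)\|_N\le C$. It suffices to prove convergence along an arbitrary free ultrafilter, and limits in $N$ are taken in that sense.

\step{Step 1: local equilibrium.}
The average of $\rho_N^\circ\circ\tau_t$ over translations and over $0\le t\le TN^2$ is admissible, by convexity of the relative entropy. The function $M_\ell V'(r)-\nabla\sigma(M_\ell r)$ is bounded and continuous. Theorem \ref{erg} therefore gives
\begin{equation}\label{block}
\lim_{\ell\to\infty}\lim_N\frac1{N^2}\int_0^{TN^2}\big\|M_\ell V'(\nabla q(t))-\nabla\sigma(M_\ell\nabla q(t))\big\|_N^2\,dt=0 .
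\end{equation}

\step{Step 2: removing the thermal motion.}
Put $b(t)=q^0(t)-q$ for $t\ge0$, and $b(t)=0$ for $t<0$. By \eqref{resp}, the equation of motion is
\[
q(t)=q+b(t)-\int_0^tk_0(t-s)\,\nabla^*V'(\nabla q(s))\,ds .
\]
Let $n(t)$ solve the linear equation $n(t)=b(t)+\int_0^tk_0(t-s)\Delta n(s)\,ds$. Its component along a normalized eigenvector $v$ of $-\Delta$ with eigenvalue $\lambda>0$ is
\[
n_v(t)=\int_0^\infty\lambda k_\lambda(s)\,\big(b_v(t)-b_v(t-s)\big)\,ds,
\]
because $\int_0^\infty\lambda k_\lambda=1$. For $0<\lambda\le4d$ we have $|k_\lambda(s)|\le Ce^{-c\lambda s}$. Condition 3 of Assumption \ref{aI} then gives $\rho_N(n_v(t)^2)\le C/\lambda$. For the constant eigenvector it gives the bound $CN^2$. Summing over the eigenvectors, we find, uniformly in $t$,
\begin{equation}\label{noise}
\|n\|_N=o(N),\qquad\|\nabla n\|_N\le C,\qquad\|M_\ell\nabla n\|_N\le C\ell^{-d/2}.
\end{equation}

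The difference $z(t)=q(t)-n(t)$ satisfies
\[
\ddot z+\gamma\dot z=-\nabla^*\cJ,\qquad\cJ=V'(\nabla q(t))-\nabla n,\qquad z(0)=q,\quad\dot z(0)=0 .
\]
Since $\|\cJ\|_N\le C$ and $\nabla^*M_\ell$ has operator norm $O(1/\ell)$, we get $\|M_\ell\dot z\|_N\le C/\ell$. Set $Y=M_\ell(z+\dot z/\gamma)$ and $r^\ell=M_\ell\nabla q(t)$. Then
\begin{equation}\label{Y}
\nabla Y=r^\ell+\mathcal E_1,\qquad\gamma\dot Y=-\nabla^*\big(\nabla\sigma(r^\ell)+\mathcal E_2\big).
\end{equation}
By \eqref{block} and \eqref{noise}, the time averages of $\|\mathcal E_1\|_N^2$ and $\|\mathcal E_2\|_N^2$ vanish as $N\to\infty$ and then $\ell\to\infty$. Moreover, $\|Y(t)-q(t)\|_N=o(N)$ for fixed $\ell$, uniformly in $t$.

\step{Step 3: comparison with the solution.}
Let $K_N(y)=N^d\prod_i(1-N|y_i|)_+$, and put $\bar w_x(t)=N(K_N*w)(x/N,t/N^2)$. A partial derivative of $K_N$ is a difference quotient, with step $1/N$, of a probability density that is bounded by $N^d$ and has width $O(1/N)$. Hence \eqref{pde} gives $\gamma\dot{\bar w}=-\nabla^*\bar\cJ$, where $\bar\cJ$ consists of local averages of $\nabla\sigma(\nabla w)$. Similarly, $\nabla\bar w$ consists of local averages of $\nabla w$. Such averages converge in $L^2$, and $\nabla\sigma$ is Lipschitz. So $\mathcal E_3=\bar\cJ-\nabla\sigma(\nabla\bar w)$ tends to zero in mean square over space and time. With \eqref{Y},
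\[
\frac\gamma2\frac d{dt}\|Y-\bar w\|_N^2=-\big(r^\ell-\nabla\bar w+\mathcal E_1,\ \nabla\sigma(r^\ell)-\nabla\sigma(\nabla\bar w)+\mathcal E_2-\mathcal E_3\big)_N .
\]
The components of $r^\ell$ at a given time commute, and $\nabla\bar w$ is numerical. By convexity of $\sigma$,
\[
(r^\ell-\nabla\bar w)\cdot\big(\nabla\sigma(r^\ell)-\nabla\sigma(\nabla\bar w)\big)\ge0
\]
as an operator. Each of the other terms contains one of $\mathcal E_1,\mathcal E_2,\mathcal E_3$, paired with a factor whose mean square over space and time is bounded. Integrate in time, divide by $N^2$, and use condition 2 of Assumption \ref{aI} for the initial value. We obtain
\[
\lim_{\ell\to\infty}\lim_N\ \sup_{t\le TN^2}N^{-2}\|Y(t)-\bar w(t)\|_N^2=0 .
\]
By Step 2 we may replace $Y(t)$ by $q(t)$. Finally, $w\in C([0,T];L^2)$, so $N^{-1}\bar w_{\lfloor Ny\rfloor}(N^2t)\to w(y,t)$ in $L^2(\tor)$, uniformly in $t$. This proves the theorem.
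\end{proof}

\end{document}
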